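\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Sph{\mathbb{S}}
\def\e{\varepsilon}
\def\les{\lesssim}
\def\db{\bar{\partial}}
\def\Db{\bar{D}}
\def\jx{\langle x \rangle}
\def\n{\mathbf{n}}
\def\DD{\mathbf{D}}
\def\cO{\mathcal{O}}
\def\cH{\mathcal{H}}
\def\cE{\mathcal{E}}
\def\cS{\mathcal{S}}
\def\cD{\mathcal{D}}
\def\cM{\mathcal{M}}
\def\cB{\mathcal{B}}
\def\cI{\mathcal{I}}
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\begin{document}
\title[On the stability of harmonic maps]{On the stability of harmonic maps under the Schr\"odinger flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Schr\"odinger maps from $\R^{2+1}$ into $\Sph^2$, with no symmetry assumption. We prove that every nonconstant harmonic map of finite energy is asymptotically stable under smooth perturbations which are small in $H^5\cap W^{2,1}$. The solution is global, and it splits into a nearby harmonic map and a free wave.
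\end{abstract}

\maketitle

\section{Introduction}

The harmonic maps $\R^2\to\Sph^2$ are the critical points of the energy
$$E(u)=\frac12\int_{\R^2}|\nabla u|^2dx .$$
Those of finite energy are known explicitly. Identify $\R^3$ with $\C\times\R$ and introduce the stereographic coordinate $z$ by
$$u=\Sigma(z)=\Big(\frac{2z}{1+|z|^2},\frac{1-|z|^2}{1+|z|^2}\Big).$$
Then they correspond to the rational functions of $x_1+ix_2$ or of $x_1-ix_2$, see \cite{sauh} and \cite{eewo}. In the theory of ferromagnets they are called Belavin--Polyakov solitons \cite{bepo}.

These maps are the stationary solutions of the Hamiltonian flow of $E$, the Schr\"odinger map equation
\beq\label{SM}
u_t=u\times\Delta u,\qquad u(0)=u_0 .
\eeq
If we put $\partial=\partial_1-i\partial_2$ and $\db=\partial_1+i\partial_2$, then \eqref{SM} reads
\beq\label{Z}
iz_t+\Delta z=\frac{2\bar z}{1+|z|^2}(\nabla z)^2,\qquad (\nabla z)^2=\partial z\,\db z .
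\eeq
Our subject is the stability of harmonic maps under this flow. They minimize the energy in their homotopy class, but the set of minimizers is not compact. A solution could drift along it and concentrate.

The problem has been studied in depth for $m$-equivariant maps, $z=e^{im\theta}f(t,r)$, near the harmonic map of degree $m$. In that class the picture is the following.
\begin{itemize}
\item If $m\geq3$, there is asymptotic stability in the energy space. This is due to Gustafson, Kang and Tsai \cite{gkt} for $m\ge4$, and to Gustafson, Nakanishi and Tsai \cite{gnt} for $m=3$.
\item If $m=2$, the nearby solutions are global, see Bejenaru, Pillai and Tataru \cite{bpt}.
\item If $m=1$, Bejenaru and Tataru \cite{bt} proved instability in $\dot H^1$ and stability in a stronger norm. Merle, Rapha\"el and Rodnianski \cite{mrr} and Perelman \cite{pe} found blow-up solutions which start arbitrarily close to the harmonic map in $\dot H^1$.
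\end{itemize}

Much less is known without symmetry. Bejenaru, Ionescu, Kenig and Tataru \cite{bikt} proved global regularity near the constant maps, and Li, Sun and Zhao \cite{lsz} recently obtained sharp asymptotics there. For larger data there are conditional results, such as the criterion of Dodson and Smith \cite{ds}. When the domain is the hyperbolic plane, whose Laplacian has a spectral gap, stability results under general perturbations were proved in \cite{llos} and \cite{li}. On $\R^2$, as far as we know, no nonconstant harmonic map was known to be stable under general perturbations, however smooth and localized. Even global existence for such perturbations was open.

Once the symmetry is dropped, a high degree no longer helps. For every harmonic map of degree $m\geq1$, the linearized operator has at zero energy $2m-1$ eigenfunctions, a resonance of size $|x|^{-1}$ and a resonance of size $1$. Hence the perturbation does not decay, and its interactions with itself have to be controlled for all time.

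We approach the problem through the idea of Bejenaru \cite{be}. He solved \eqref{Z} for small rough data directly in the coordinate $z$, on the basis of two facts. The null form $(\nabla z)^2$ vanishes on the worst interactions. The factor in front of it lies in an algebra, and the space of forcing terms is a module over that algebra. In \cite{be} the worst interactions are the resonant ones between free waves. For us they are those between zero energy states, and the same null form removes them, because $\db$ annihilates all these states.

More precisely, let $v(t,x)$ be the stereographic coordinate of $u(t,x)$ centered at the point $Q(x)$, where $Q$ is the harmonic map. The equation becomes
$$v_t=iD\psi-i\Gamma\psi ,$$
where $D$ is a fixed first order operator, $\psi$ represents $\db z$, and $\Gamma$ is small. Every term contains $\psi$, and $\psi$ disperses. The coefficient $\Gamma$ does not decay, and a bound for $\psi$ in $L^2_t$ is not enough to integrate the equation. So we look for two spaces of functions of time with these properties:
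\begin{itemize}
\item ({\it linear property}) locally in space, $\psi$ belongs to a space $W$;
\item ({\it algebra property}) primitives of elements of $W$ belong to an algebra of bounded functions, and $W$ is a module over this algebra.
\end{itemize}
At low frequencies we take $W=L^1+\dot B^{-1/2}_{2,1}$ and the algebra $L^\infty\cap\dot B^{1/2}_{2,\infty}$. These are modeled on the spaces $\mathcal{Y}^s+X^{s,-\frac12,1}$ and $Y^s\cap X^{s,\frac12,\infty}$ of \cite{be}, with the modulation measured from $\tau=0$ instead of the paraboloid. With them all the zero energy states are handled at once, and we need no modulation parameters and no gauge condition.

After a rotation of the sphere we may assume that $Q(\infty)=\Sigma(0)$. We write $H^\infty=\bigcap_kH^k$.

\begin{theorem}\label{T}
Let $Q:\R^2\to\Sph^2$ be a nonconstant harmonic map of finite energy, with $Q(\infty)=\Sigma(0)$. There are $\delta_0,C>0$ with the following property. Let $u_0:\R^2\to\Sph^2$ satisfy $u_0-Q\in H^\infty$ and
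$$\delta:=\|u_0-Q\|_{H^5}+\|u_0-Q\|_{W^{2,1}}\le\delta_0 .$$

a) The solution of \eqref{SM} is smooth and global, and $\sup_t\|u(t)-Q\|_{H^5}\le C\delta$.

b) There are harmonic maps $Q_\pm$ of the same degree as $Q$, and $w_\pm\in H^5(\R^2;\C)$, such that $\|Q_\pm-Q\|_{H^5}+\|w_\pm\|_{H^5}\le C\delta$ and, as $t\to\pm\infty$,
$$\|u(t)-Q_\pm\|_{W^{1,\infty}}\to0,\qquad \big\|\nabla\big(u(t)-Q_\pm-(e^{it\Delta}w_\pm,0)\big)\big\|_{L^2}\to0 .$$
\end{theorem}

Neither $Q$ nor the perturbation is assumed to have any symmetry, so the theorem covers all configurations of several solitons. In degree one, the condition $Q_\pm-Q\in L^2$ forces $Q_\pm$ to be translates of $Q$.

By \cite{mrr} and \cite{pe}, smallness in $\dot H^1$ would not suffice. Our norm is however stronger than those of the equivariant theory, so Theorem \ref{T} does not contain the results listed above. We have not tried to optimize it.

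Besides \cite{be}, the proof borrows from several places. The use of the $\db$ derivative as the dispersive variable, with the factorization of the linearized operator, comes from the equivariant theory \cite{gkt}, \cite{gnt}, \cite{bt}. A logarithmic gain at low frequency and Besov type regularity in time are already used in \cite{bt} for $m=1$. Our zero energy expansion follows the scheme of Murata \cite{mu} and Jensen and Nenciu \cite{jn}; see Kova\v r\'ik \cite{ko} for magnetic operators. Proposition \ref{free} is a retarded version of the improved Strichartz estimates for radial waves, see \cite{tao} and \cite{gw}.

Section \ref{not} sets up the equation and the spaces and states the a priori bounds. Section \ref{alg} contains the algebra properties. Sections \ref{lin}, \ref{bil} and \ref{en} contain the linear, bilinear and energy estimates. The theorem is proved in Section \ref{end}.

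\section{Notations and Definitions}\label{not}

The constants implicit in $\les$ may depend on $Q$. They never depend on the time interval, and they depend on the parameter $\Lambda$ below only when we write $\les_\Lambda$ or $C_\Lambda$. With $\jx=(1+|x|^2)^{1/2}$ we set
$$\|g\|_{L^p_\sigma}=\|\jx^\sigma g\|_{L^p},\qquad \|g\|_{H^k_\sigma}^2=\sum_{j\le k}\|\nabla^jg\|^2_{L^2_\sigma},\qquad L^pE=L^p(\R_t;E).$$
The symbol $\cO$ stands for any smooth function of $x$, possibly vector or matrix valued, which depends only on $Q$ and is $O(\jx^{-3})$ together with all its derivatives.

We use the classical local theory \cite{ssb}, \cite{dw}, \cite{mc}. If $\nabla u_0\in H^\infty$, then \eqref{SM} has a unique solution with $\nabla u$ continuous in time with values in $H^\infty$, and it continues as long as $\|\nabla u(t)\|_{H^4}$ is bounded. By the equation, $u-Q$ is then $C^1$ with values in $H^\infty$.

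\subsection{The equation near $Q$}

The reflection $x_2\mapsto-x_2$ preserves \eqref{SM}. So we may assume that $Q=\Sigma(q/p)$, where $p,q$ are coprime polynomials in $x_1+ix_2$ and $m=\deg p>\deg q$. The symmetry $z\mapsto\bar z(-t,x_1,-x_2)$ allows us to consider only $t\ge0$. Define
$$\varphi=\tfrac12\log(|p|^2+|q|^2),\qquad \kappa=e^{-2\varphi}(p\,\partial q-q\,\partial p).$$
Then $2\Delta\varphi=|\kappa|^2$. The function $\kappa$ has finitely many zeros, and it is $O(\jx^{-2})$ with all its derivatives. We put
$$D=\partial-2\partial\varphi,\qquad \Db=\db+2\db\varphi=-D^* .$$
These are the operators $\nabla_{A,1}\mp i\nabla_{A,2}$, where $\nabla_A=\nabla+iA$ and $A=2(\partial_2\varphi,-\partial_1\varphi)$. Since $[D,\Db]=2|\kappa|^2$,
\beq\label{L}
L:=-\Db D=D^*D=-\nabla_A^2+|\kappa|^2 .
\eeq
The zero energy states of the introduction are the functions $e^{-2\varphi}(x_1+ix_2)^k$, $0\le k\le 2m$, which lie in the kernel of $\Db$.

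The vectors $e_0=e^{-\varphi}(p,q)$ and $e_1=e^{-\varphi}(-\bar q,\bar p)$ are the columns of a matrix in $SU(2)$, all of whose derivatives are bounded. As long as $u\neq-Q$ we define $v(t,x)\in\C$ by
$$u=\Sigma(Z_2/Z_1),\qquad Z=e_0+ve_1 .$$
Thus $u-Q$ is a rotation of $\Sigma(v)-\Sigma(0)$. For small perturbations we have $\|v\|_{H^5}\approx\|u-Q\|_{H^5}$ and $\|v(0)\|_{W^{2,1}}\les\delta$.

\begin{lemma}
Let
\beq\label{psi}
\psi=\Db v+\bar\kappa v^2,\qquad \gamma=\frac{2\bar v}{1+|v|^2},\qquad \Gamma=\gamma\,(\kappa+Dv).
\eeq
Then $u$ is holomorphic if and only if $\psi=0$. If $u$ solves \eqref{SM}, then
\beq\label{veq}
v_t=i(D-\Gamma)\psi ,
\eeq
\beq\label{peq}
\psi_t+iL\psi=-i\Db(\Gamma\psi)+2\bar\kappa vv_t .
\eeq
\end{lemma}

\begin{proof}
We have
$$\partial e_0=\partial\varphi\,e_0+\kappa e_1,\quad \db e_0=-\db\varphi\,e_0,\quad \partial e_1=-\partial\varphi\,e_1,\quad \db e_1=\db\varphi\,e_1-\bar\kappa e_0 .$$
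Hence $\det(Z,Z_t)=v_t$, $\det(Z,\db Z)=\psi$ and $\det(Z,\partial Z)=\kappa+Dv$. For $z=Z_2/Z_1$ we have $dz=Z_1^{-2}\det(Z,dZ)$. This proves the first claim and turns \eqref{Z} into
\beq\label{Zeq}
v_t=i\Big(\partial-2\frac{\partial Z_1}{Z_1}-\frac{2\bar z\,\partial z}{1+|z|^2}\Big)\psi=i\Big(\partial-2\frac{\bar Z\cdot\partial Z}{|Z|^2}\Big)\psi .
\eeq
Where $Z_1=0$, the chart $-1/z$ gives the same result. Since $\bar Z\cdot\partial Z=|Z|^2\partial\varphi+\bar v(\kappa+Dv)$, we obtain \eqref{veq}. Differentiating $\psi$ in time gives \eqref{peq}.
\end{proof}

The potential $A$ decays only like $|x|^{-1}$ and has nonzero flux. To compare $L$ with $-\Delta$ we add a second component. Fix a real $\chi\in C_c^\infty$ which does not vanish at the zeros of $p$, and let
$$\n=(|p|^4+\chi^2)^{-1/2}\,(\bar p^2,\chi)\in\C^2 .$$
This is a smooth unit vector, equal to $(\bar p/p,0)$ for large $x$. There $\varphi-\log|p|=\frac12\log(1+|q/p|^2)$, whose gradient is $O(|x|^{-3})$. Therefore
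\beq\label{n}
\nabla(\n g)=\n\nabla_Ag+\cO g ,
\eeq
and \eqref{peq} gives
\beq\label{flat}
\begin{split}
&(\partial_t-i\Delta)(\n\psi)=F_*-i\db(\n\Gamma\psi),\\
&F_*=\cO\nabla\psi+\cO\psi+\cO\Gamma\psi+2\n\bar\kappa vv_t .
\end{split}
\eeq

\subsection{Function spaces}

Let $\Pi_\mu$ be the multiplier in time with symbol $\theta(\tau/\mu)$, where $\theta$ is smooth, even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $S_0=1-\Pi_1$ and $S_j=\Pi_{2^{1-j}}-\Pi_{2^{-j}}$ for $j\geq1$. Thus $S_j$ localizes to $|\tau|\geq2^{-j}$, and also to $|\tau|\le2^{2-j}$ if $j\geq1$. For a Hilbert space $E$ we define $X(E)\subset L^2E$ and $W(E)$ by
$$\|F\|_{X(E)}=\sum_{j\geq0}2^{j/2}\|S_jF\|_{L^2E},\qquad W(E)=L^1E+X(E).$$
The coefficients are measured, for any Banach space $E$, by
$$[g]_E=\sup_{s\in\R}\ \langle s\rangle^{-1/2}\|g(\cdot+s)-g\|_{L^2E}.$$

In the space variable we use the Hilbert space $Y$ with norm
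$$\|g\|_Y^2=\|g\|_{L^2_{-6/5}}^2+\|\nabla g\|_{L^2_{-4/5}}^2 .$$
It contains the constants, $C_c^\infty$ is dense in it, and $Y^*=L^2_{6/5}+\operatorname{div}L^2_{4/5}$. Since $|A|\les\jx^{-1}$, we may replace $\nabla$ by $\nabla_A$ in this norm. We denote by $\cH$ the space with norm $\|L^{-1/2}g\|_{L^2}$, which is dual to the norm $\|Dg\|_{L^2}$. The operators
\beq\label{Dbar}
\Db:L^2\to\cH,\qquad \Db:L^2_{4/5}\to Y^*
\eeq
are bounded, by duality.

\subsection{The a priori bounds}

Consider a smooth solution on $[0,T]$. We extend $v$, $\psi$ and $\Gamma$ by zero to all $t\in\R$. The symbols $v_t$ and $\psi_t$ denote the classical derivatives, also extended by zero. Define
$$\cE=\|v\|_{L^\infty H^5},\qquad \cS=\|\psi\|_{L^2H^4_{-4/5}},\qquad \cD=\|\psi\|_{L^2W^{1,8}},$$
$$\cM=\|\psi\|_{W(Y)}+\|\psi\|_{L^2Y}+\|v_t\|_{W(L^2_{-4/5})},\qquad \e=\cE+\cS+\cD+\cM .$$

\begin{prop}\label{apriori}
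There is $\e_0>0$ such that, if $\e\le\e_0$, then for all $\Lambda\geq2$
\begin{align}
\cE&\les\delta+\e^{3/2},\label{aE}\\
\cS&\les\cE+\|\psi\|_{L^2L^8}+\e^{3/2},\label{aS}\\
\cM&\les\Lambda^{-1/2}\e+C_\Lambda(\cE+\e^2),\label{aM}\\
\|\psi\|_{L^2L^8}&\les\delta+\cM+\e^2,\label{aD0}\\
\cD&\les\delta+\cM+\cS+\e^2.\label{aD1}
\end{align}
\end{prop}

\section{Algebra Properties}\label{alg}

We first record that, for $g\in L^\infty E$ and $j\geq0$,
\beq\label{tail}
\|g-\Pi_{2^{-j}}g\|_{L^2E}\les2^{j/2}[g]_E .
\eeq
Indeed, $\Pi_{2^{-j}}$ is the convolution with a Schwartz function of integral one and width $2^j$.

\begin{prop}\label{algebra}
Let $E$ and $E_3$ be Hilbert spaces.

a) If $g\in C^1([0,T];E)$ is extended by zero, then $[g]_E\les\|g_t\|_{W(E)}+\|g\|_{L^\infty E}$.

b) Suppose that multiplication is bounded from $E_1\times E$ to $E_3$ and from $E_2\times E$ to $E_4$, and that $E_3\subset E_4$. Then
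$$\|gF\|_{L^1E_4+X(E_3)}\les\big(\|g\|_{L^\infty E_1}+[g]_{E_2}\big)\|F\|_{W(E)} .$$
In particular, multiplication by $1_{t>0}$ is bounded on $W(E)$.

c) If $g\in L^2E\cap L^\infty E$, then $|\int\langle F,g\rangle dt|\les\|F\|_{X(E^*)}[g]_E$.
\end{prop}

\begin{proof}
a) The difference $g(t+s)-g(t)$ equals $\int_t^{t+s}g_t$ plus the contributions of the jumps at $0$ and $T$. The latter have norm $\les|s|^{1/2}\|g\|_{L^\infty E}$ in $L^2E$. Write $g_t=F^0+F^1$ with $F^0\in L^1E$ and $F^1\in X(E)$. By Young's inequality $F^0$ contributes at most $|s|^{1/2}\|F^0\|_{L^1E}$. By Plancherel $S_jF^1$ contributes $\les\min(|s|,2^j)\|S_jF^1\|_{L^2E}$, and $\min(|s|,2^j)\le|s|^{1/2}2^{j/2}$.

b) The claim is clear for $F\in L^1E$. For $F\in X(E)$ we split
$$gS_jF=(\Pi_{2^{-j-2}}g)S_jF+(g-\Pi_{2^{-j-2}}g)S_jF .$$
The first term has frequencies $|\tau|\geq2^{-j-1}$, so its $X(E_3)$ norm is $\les2^{j/2}\|g\|_{L^\infty E_1}\|S_jF\|_{L^2E}$. By \eqref{tail} and Cauchy--Schwarz, the second has $L^1E_4$ norm $\les2^{j/2}[g]_{E_2}\|S_jF\|_{L^2E}$. Now we sum in $j$.

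c) The pairing of $S_jF$ with $\Pi_{2^{-j-2}}g$ vanishes, so this also follows from \eqref{tail}.
\end{proof}

\section{Linear estimates}\label{lin}

This section has two results. The first is the linear property announced in the introduction.

\begin{theorem}\label{linear}
Let $\psi\in C^1([0,T];H^\infty)$ solve $\psi_t+iL\psi=F$, and extend $\psi$ and $F$ by zero. Then
$$\|\Pi_\Lambda\psi\|_{W(Y)}+\|\Pi_\Lambda\psi\|_{L^2Y}\les_\Lambda\|\psi(0)\|_\cH+\|\psi(T)\|_\cH+\|F\|_{L^1\cH+X(Y^*)} .$$
\end{theorem}

The second concerns the free waves emitted by a localized source. Put
$$\cI F(t)=\int_{-\infty}^te^{i(t-s)\Delta}F(s)ds,\qquad \|F\|_\sharp=\sup_{j\geq0}2^{j/2}\|S_jF\|_{L^2L^2_{6/5}} .$$

\begin{prop}\label{free}
If $F\in L^2L^2_{6/5}$ has compact support in time, then
\beq\label{f1}
\|\cI F\|_{L^2L^8}\les\|F\|_\sharp ,
\eeq
\beq\label{f2}
\|\nabla\cI F\|_{L^2L^8}\les\|F\|_{L^2H^1_{6/5}} .
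\eeq
\end{prop}

\subsection{Basic Estimates}

\begin{lemma}\label{hardy}
We have $\|g\|_{L^6_{-2/5}}+\|g\|_Y\les\|Dg\|_{L^2}$ for $g\in H^1$. By duality, $L^{6/5}_{2/5}\subset\cH$ and $Y^*\subset\cH$.
\end{lemma}

\begin{proof}
Let $\|Dg\|_{L^2}=1$. By \eqref{L}, the $L^2$ norms of $\nabla_Ag$, $\nabla|g|$ and $\kappa g$ are at most one. By Poincar\'e's inequality, the mean of $|g|$ is $\les1$ on the unit disc and $\les1+k$ on the disc of radius $2^k$. The Sobolev--Poincar\'e inequality then bounds the $L^6$ norm of $g$ on the latter disc by $C(1+k)2^{k/3}$. Since $\frac13<\frac25$, the first bound follows. The second follows from it because $L^6_{-2/5}\subset L^2_{-6/5}$.
\end{proof}

\begin{prop}\label{res}
The resolvent $R(\lambda)=(L-\lambda)^{-1}:Y^*\to Y$ is uniformly bounded on bounded subsets of $\C\setminus[0,\infty)$. It has boundary values on $(0,\infty)$, and
\beq\label{log}
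\|R(\lambda+i0)-R(\lambda-i0)\|_{Y^*\to Y}\les_\Lambda\langle\log\lambda\rangle^{-2},\qquad 0<\lambda\le4\Lambda .
\eeq
\end{prop}

\begin{proof}
{\bf Case 1: $\lambda$ away from zero.} We quote the limiting absorption principle. Let $A$ and $V$ be real smooth symbols of order $-1$, with $|\operatorname{curl}A|+|V|\les\jx^{-2}$, and let $\sigma>\frac12$. Then the resolvent of $-\nabla_A^2+V$, as a map from $L^2_\sigma$ to $L^2_{-\sigma}$, is locally bounded up to $(0,\infty)$ from either side, and has boundary values there. See \cite{is}; this also follows from Mourre's theorem \cite{mo} and the absence of positive eigenvalues \cite{iu}.

We apply it with $\sigma=\frac45$. The operator $R(-1)$ gains two derivatives in the weighted Sobolev spaces, and
$$R(\lambda)=R(-1)+(\lambda+1)R(-1)^2+(\lambda+1)^2R(-1)R(\lambda)R(-1).$$
This gives the bound from $Y^*$ to $Y$.

{\bf Case 2: $\lambda$ near zero.} Let $U(x)\in SU(2)$ have first column $\n$, and put
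$$P=U\operatorname{diag}\big(L,\,-\nabla_{-A}^2+|\kappa|^2\big)U^* .$$
Multiplication by $U$ preserves $Y$ and $Y^*$, now with values in $\C^2$, so it suffices to treat $P$. By \eqref{n} and its conjugate, $P=-\Delta+V$ with $V=\cO\nabla+\cO$. The operator $V$ maps $Y$ into $L^2_{9/5}$. Hence it is compact from $Y$ to $Y^*$.

Write $\lambda=-k^2$ with $\re k>0$ and $|k|\le1$. The kernel of the free resolvent is
$$\frac1{2\pi}K_0(k|x|)=\ell-\frac1{2\pi}\log|x|+E_k(x),\qquad \ell=c_0-\frac1{2\pi}\log k ,$$
where $K_0$ is the modified Bessel function and the real constant $c_0$ is such that $E_k(0)=0$. The expansions of $K_0$ at zero and at infinity give, up to $\re k=0$,
$$|E_k(x)|\les|kx|^{1/10},\qquad |\nabla E_k(x)|+|\nabla^2E_k(x)|\les|k|^{1/2}|x|^{-1/2}.$$
The kernels
$$\jx^{-6/5}|x-y|^{1/10}\langle y\rangle^{-6/5}\qquad\text{and}\qquad\jx^{-4/5}|x-y|^{-1/2}\langle y\rangle^{-4/5}$$
are square integrable, the second by the Hardy--Littlewood--Sobolev inequality. So convolution with $E_k$, which we also call $E_k$, has norm $O(|k|^{1/10})$ from $Y^*$ to $Y$.

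The convolution $G$ with $-\frac1{2\pi}\log|x|$ is bounded from $Y^*$ to $Y$ as well. Indeed, $G:L^2_{6/5}\to L^2_{-6/5}$ is Hilbert--Schmidt, $\nabla G$ maps $L^2_{4/5}\subset L^{4/3}$ into $L^4\subset L^2_{-4/5}$, and $\nabla^2G$ is bounded on $L^2$.

Let $f\in Y^*$ and $g=(P-\lambda)^{-1}f$. Set $h=f-Vg$ and $c=\ell\langle h,1\rangle\in\C^2$. Then $g=Gh+E_kh+c$, and
\beq\label{sys}
h+V(Gh+E_kh+c)=f,\qquad \langle h,1\rangle-\ell^{-1}c=0 .
\eeq
Consider first this system with $E_k$ and $\ell^{-1}$ replaced by zero. It is a compact perturbation of the identity on $Y^*\times\C^2$, and we claim that it is injective.

If $(h,c)$ is in its kernel, then $g=Gh+c$ solves $Pg=0$. Moreover $h=-Vg\in L^2_{9/5}$ has mean zero. Hence
$$Gh(x)=-\frac1{2\pi}\int\log\frac{|x-y|}{\jx}\,h(y)dy$$
is bounded, by Cauchy--Schwarz. Take real cutoffs $\zeta_l\in C_c^\infty$ with $\zeta_l\to1$ and $\|\nabla\zeta_l\|_{L^2}\to0$, as is possible in two dimensions. Then
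$$\|\kappa\zeta_lg\|_{L^2}^2\le\langle P(\zeta_lg),\zeta_lg\rangle=\int|\nabla\zeta_l|^2|g|^2dx\to0 .$$
Thus $g=0$, and so $h=0$ and $c=0$.

By the Fredholm alternative the limiting system is invertible. A Neumann series in \eqref{sys} now gives, for small $k$,
$$(P-\lambda)^{-1}=\mathcal R(1/\ell)+O(|k|^{1/10})$$
as maps from $Y^*$ to $Y$, where $\mathcal R$ is holomorphic near $0$. This proves the uniform bound. On the two sides of $(0,\infty)$ the values of $\ell$ differ by $i/2$. So those of $1/\ell$ differ by $O(|\log\lambda|^{-2})$, which is \eqref{log}.
\end{proof}

\subsection{Proofs of the linear estimates}

\begin{proof}[Proof of Theorem \ref{linear}]
Let $K_\eta(t)=1_{t>0}e^{-\eta t-itL}$ for $\eta>0$, and $K(t)=1_{t>0}e^{-itL}$. We first show that
\beq\label{hom}
\|\Pi_\Lambda(Kg)\|_{W(Y)}\les_\Lambda\|g\|_\cH .
\eeq
We split $g$ according to the spectrum of $L$.

Suppose that $g$ has spectrum in $[4\Lambda,\infty)$. For $\lambda\geq4\Lambda$ we have $|\Pi_\Lambda(1_{t>0}e^{-it\lambda})|\les_\Lambda\lambda^{-1}\langle t\rangle^{-2}$. By Lemma \ref{hardy} and the spectral theorem, $\|\Pi_\Lambda(Kg)(t)\|_Y\les_\Lambda\langle t\rangle^{-2}\|g\|_\cH$, which is integrable.

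Suppose that $g$ has spectrum in $[0,4\Lambda]$. Then $S_je^{-itL}g=e^{-itL}g_j$, where $g_j=s_j(L)g$ and $s_j$ is the symbol of $S_j$. We use Kato's argument \cite{ka}. By Stone's formula, the $TT^*$ operator of $f\mapsto e^{-itL}1_J(L)f$ is a multiplier in time, whose symbol is a constant multiple of $1_J(\lambda)(R(\lambda+i0)-R(\lambda-i0))$. Here $J\subset(0,4\Lambda]$ is any compact interval. So \eqref{log} gives
$$\|e^{-itL}g_j\|_{L^2Y}\les_\Lambda\langle j\rangle^{-1}\|g_j\|_{L^2}\les_\Lambda\langle j\rangle^{-1}2^{-j/2}\|g_j\|_\cH .$$
By Cauchy--Schwarz in $j$ we get $\|e^{-itL}g\|_{X(Y)}\les_\Lambda\|g\|_\cH$. This is where the logarithmic gain is needed. Both $1_{t>0}$ and $\Pi_\Lambda$ are bounded on $W(Y)$, so \eqref{hom} is proved.

Now write $F=F^0+F^1$ with $F^0\in L^1\cH$ and $F^1\in X(Y^*)\subset L^2\cH$. Let $\nu$ be the $\cH$-valued measure $F^0dt+\psi(0)\delta_{t=0}-\psi(T)\delta_{t=T}$. On the whole line we have $(\partial_t+iL)\psi=\nu+F^1$, hence
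$$\psi=K_\eta*\nu+K_\eta*F^1+\eta K_\eta*\psi .$$
Let $\eta\to0$. The last term tends to zero in $L^\infty L^2$. The first tends to $K*\nu$ pointwise and boundedly, and $\Pi_\Lambda(K*\nu)$ is estimated by \eqref{hom} and Minkowski's inequality. Convolution with $K_\eta$ acts on the mode $e^{-it\tau}$ as $-iR(\tau+i\eta)$. By Proposition \ref{res} and Plancherel,
$$\|\Pi_\Lambda(K_\eta*F^1)\|_{X(Y)}\les_\Lambda\|F^1\|_{X(Y^*)},\qquad 0<\eta\le1,$$
and this bound passes to the weak limit. We have proved the estimate in $W(Y)$. The one in $L^2Y$ follows, since $\Pi_\Lambda=\Pi_{2\Lambda}\Pi_\Lambda$ and $\Pi_{2\Lambda}$ maps $W(Y)$ into $L^2Y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{free}]
For $\mu\in2^{\mathbb Z}$, let $F_\mu$ and $U_\mu$ be the images of $F$ and $\cI F$ under $\Pi_\mu-\Pi_{\mu/2}$. Since $\cI F(t)$ is bounded in $L^2$ and tends weakly to zero as $|t|\to\infty$, we have $\cI F=\sum U_\mu$ as distributions. We claim that
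\begin{align}
\|U_\mu\|_{L^2L^8}&\les\mu^{-1/8}\|F_\mu\|_{L^1_xL^2_t},\label{c1}\\
\|\nabla U_\mu-i\nabla\Delta^{-1}F_\mu\|_{L^2L^8}&\les\mu^{3/8}\|F_\mu\|_{L^1_xL^2_t}.\label{c2}
\end{align}
As $L^2L^2_{6/5}\subset L^1_xL^2_t$, summing \eqref{c1} gives \eqref{f1}. For \eqref{f2} we apply \eqref{c1} to $\nabla F$ when $\mu>1$. When $\mu\le1$ we use \eqref{c2}, together with $\|\nabla\Delta^{-1}\Pi_1F\|_{L^2L^8}\les\|F\|_{L^2L^{8/5}}$.

By scaling, translation and Minkowski's inequality, it is enough to prove the claim for $\mu=1$ and a point source $h(t)\delta_{x=0}$, where $h(t)=\int_{|\tau|\approx1}e^{-it\tau}\hat h(\tau)d\tau$. Then
$$U_1(t,x)=\frac1{2\pi i}\int e^{-it\tau}K_0(k|x|)\hat h(\tau)d\tau ,$$
with $k=\sqrt{-\tau}$ for $\tau<0$ and $k=-i\sqrt\tau$ for $\tau>0$. In \eqref{c2}, $K_0(k|x|)$ is replaced by $\nabla(K_0(k|x|)+\log|x|)$.

If $|x|\le1$ or $\tau<0$, both kernels are smooth functions of $\tau$ with values in $L^8_x$. After a cutoff to $|\tau|\approx1$ their Fourier transforms lie in $L^1L^8$, and Young's inequality applies. The same holds for $\nabla\log|x|$ on $|x|\geq1$. By the asymptotics of $K_0$ and $K_0'$, what is left is a sum over dyadic $N\geq1$ of operators of the form
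$$T_Nh(t,x)=N^{-1/2}1_{r\approx N}\int e^{i(r\sqrt\tau-t\tau)}b(r,\tau)\hat h(\tau)d\tau,\qquad r=|x|,$$
possibly multiplied by $x/r$. Here $b$ is supported in $\tau\approx1$ and has bounded $\tau$ derivatives.

Plancherel gives $\|T_Nh\|_{L^2L^2}\les N^{1/2}\|h\|_{L^2}$. To estimate the $L^2L^\infty$ norm we evaluate at an arbitrary measurable $r(t)\approx N$. The resulting $TT^*$ operator has, up to a constant, the kernel
$$N^{-1}\int e^{i((r(t)-r(s))\sqrt\tau-(t-s)\tau)}\,b(r(t),\tau)\overline{b(r(s),\tau)}\,d\tau .$$
By van der Corput's lemma in the variable $\sqrt\tau$, this is $\les N^{-1}|t-s|^{-1/2}$. For $|t-s|\gg N$ the phase is not stationary and the kernel is $\les N^{-1}|t-s|^{-2}$. Schur's test gives $\|T_Nh\|_{L^2L^\infty}\les N^{-1/4}\|h\|_{L^2}$. By H\"older's inequality,
$$\|T_Nh\|_{L^2L^8}\les N^{\frac18-\frac3{16}}\|h\|_{L^2}=N^{-\frac1{16}}\|h\|_{L^2},$$
and we can sum in $N$.
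\end{proof}

\section{Bilinear estimates}\label{bil}

In this section and the next we assume $\e\le\e_0\ll1$. We write $d(t)=\|\psi(t)\|_{W^{1,8}}$, so that $\|d\|_{L^2}\le\e$ and $|\psi|\les d$. By \eqref{psi}, the norms of $\psi$ and $\Gamma$ in $L^\infty H^4$ are $\les\cE$.

\begin{theorem}\label{B}
a) The perturbation satisfies
\beq\label{b1}
[v]_{H^2_{-4/5}}\les\e,\qquad |\nabla_Av|\les\e\jx^{-2}+d .
\eeq

b) With $\mathcal N=L^1L^2+X(L^2_{4/5})$ we have
\beq\label{b2}
\|\Gamma\psi\|_{\mathcal N}+\|\kappa\bar v\psi\|_{\mathcal N}+\|\bar\kappa vv_t\|_{L^1\cH+X(Y^*)}\les\e^2 .
\eeq

c) We can split $\Gamma=\Gamma_1+\Gamma_2$ so that
\beq\label{b3}
\|\Gamma_1\psi\|_{L^2H^2_{6/5}}+\|\Gamma_2\psi\|_{L^1H^1}+\|\Gamma_2\psi\|_{L^{4/3}W^{2,8/7}}\les\e^2 .
\eeq
\end{theorem}

The splitting separates the localized part of $Dv$ from its dispersive part. It uses the Beurling transform $\cB=\partial\db^{-1}$, which is bounded on $W^{k,r}$ for $1<r<\infty$.

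\begin{lemma}\label{beur}
If $1<\sigma\le2$, then $\|\cB g\|_{L^\infty_\sigma}\les\|g\|_{H^2_\sigma}$.
\end{lemma}

\begin{proof}
The kernel of $\cB$ has size $|x-y|^{-2}$ and mean zero on circles. Where $|x-y|\le1$ we use the H\"older continuity of $g$. Where $1\le|x-y|\le|x|/2$ we use Cauchy--Schwarz and $\langle y\rangle\approx\jx$. In the remaining region the kernel is $\les\jx^{-2}$, and $g\in L^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
{\bf Regularity in time.} Proposition \ref{algebra} a) gives $[v]_{L^2_{-4/5}}\les\e$. Write $\delta_sg=g(\cdot+s)-g$. Then
$$\Db\,\delta_sv=\delta_s\psi-\bar\kappa\,(v(\cdot+s)+v)\,\delta_sv .$$
Interior elliptic estimates on unit discs, summed with the weight, give
$$\|\delta_sv\|_{H^2_{-4/5}}\les\|\delta_s\psi\|_{H^1_{-4/5}}+\|\delta_sv\|_{L^2_{-4/5}} .$$
The first term on the right has norm at most $2\cS$ in $L^2_t$. This proves the first bound in \eqref{b1}.

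{\bf The splitting.} By \eqref{n} and \eqref{psi},
\beq\label{dbar}
\db(\n v)=\n\psi+\rho,\qquad \rho=\cO v-\n\bar\kappa v^2 .
\eeq
We apply $\cB$ and use \eqref{n} again. This gives $Dv=a+\beta$, where
$$a=\bar\n\cdot\cB\rho+\cO v,\qquad \beta=\bar\n\cdot\cB(\n\psi).$$
We have $\|\beta\|_{W^{1,8}}\les d$ and $\|\beta\|_{H^4}\les\e$. We also have $\|\rho\|_{H^4_2}\les\e$ and $\|\delta_s\rho\|_{H^2_{6/5}}\les\|\delta_sv\|_{H^2_{-4/5}}$. So Lemma \ref{beur} yields
$$\sum_{k\le2}|\nabla^ka|\les\e\jx^{-2},\qquad [a]_{L^\infty_{6/5}}\les\e .$$
Since $\Db v=\psi-\bar\kappa v^2$, the second bound in \eqref{b1} follows.

We define $\Gamma_1=\gamma(\kappa+a)$ and $\Gamma_2=\gamma\beta$. As $|\delta_s\gamma|\les|\delta_sv|\les\jx^{4/5}\|\delta_sv\|_{H^2_{-4/5}}$, we obtain
\beq\label{G1}
\sum_{k\le2}|\nabla^k\Gamma_1|\les\e\jx^{-2},\qquad [\Gamma_1]_{L^\infty_{6/5}}\les\e .
\eeq
The function $\kappa\bar v$ obeys the same bounds.

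{\bf Proof of \eqref{b3}.} By \eqref{G1}, $\|\Gamma_1\psi\|_{L^2H^2_{6/5}}\les\e\cS$. Next,
$$\|\Gamma_2\psi\|_{H^1}\les\|\gamma\|_{W^{1,4}}\|\beta\|_{W^{1,8}}\|\psi\|_{W^{1,8}}\les\e d^2,$$
which has norm $\les\e^3$ in $L^1_t$. For $g=\beta$ or $g=\psi$, the Gagliardo--Nirenberg inequality gives
$$\|g\|_{W^{2,4}}\les\|g\|_{W^{1,8}}^{1/2}\|g\|_{W^{3,8/3}}^{1/2}\les(\e d)^{1/2}.$$
Since $\frac78=\frac12+\frac18+\frac14$, it follows that
$$\|\Gamma_2\psi\|_{W^{2,8/7}}\les\|\gamma\|_{H^2}\big(\|\beta\|_{W^{1,8}}\|\psi\|_{W^{2,4}}+\|\beta\|_{W^{2,4}}\|\psi\|_{W^{1,8}}\big)\les(\e d)^{3/2}.$$
This has norm $\les\e^3$ in $L^{4/3}_t$.

{\bf Proof of \eqref{b2}.} We already know that $\Gamma_2\psi$ is $O(\e^3)$ in $L^1L^2$. For $\Gamma_1\psi$ and $\kappa\bar v\psi$ we use \eqref{G1} and Proposition \ref{algebra} b), with
$$(E,E_1,E_2,E_3,E_4)=(L^2_{-6/5},\,L^\infty_2,\,L^\infty_{6/5},\,L^2_{4/5},\,L^2).$$
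For the last term we take $g=\bar\kappa v$, $F=v_t$ and
$$(E,E_1,E_2,E_3,E_4)=(L^2_{-4/5},\,L^\infty_2,\,L^3_{6/5},\,L^2_{6/5},\,L^{6/5}_{2/5}).$$
Here $[g]_{E_2}\les\e$ by \eqref{b1}, and $E_3\subset E_4$ because $\jx^{-4/5}\in L^3$. Finally $E_3\subset Y^*$, and $E_4\subset\cH$ by Lemma \ref{hardy}.
\end{proof}

\section{Energy estimates}\label{en}

Here we prove \eqref{aE} and \eqref{aS}. At the top order we differentiate covariantly along $u$, as in the local theory \cite{dw}. For $\alpha=0,1,2$, with $\partial_0=\partial_t$, put
$$\Psi_\alpha=\frac{\det(Z,\partial_\alpha Z)}{|Z|^2},\qquad a_\alpha=\frac{\im(\bar Z\cdot\partial_\alpha Z)}{|Z|^2},\qquad \DD_\alpha=\partial_\alpha-2ia_\alpha .$$
The equality of the mixed derivatives of $Z/|Z|$ gives the usual identities
\beq\label{str}
\DD_\alpha\Psi_\beta=\DD_\beta\Psi_\alpha,\qquad [\DD_\alpha,\DD_\beta]=iF_{\alpha\beta},\qquad F_{\alpha\beta}=4\im(\Psi_\alpha\bar\Psi_\beta).
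\eeq
Let $\DD=\DD_1-i\DD_2$, $\bar\DD=\DD_1+i\DD_2=-\DD^*$ and
$$\Psi=\Psi_1+i\Psi_2=\frac{\psi}{1+|v|^2},\qquad \Phi=\Psi_1-i\Psi_2=\frac{\kappa+Dv}{1+|v|^2}.$$
Then \eqref{Zeq} says that $\Psi_0=i\DD\Psi$. By \eqref{str}, $\DD_0\Psi=i\bar\DD\DD\Psi$. From \eqref{b1} we know that
\beq\label{size}
|\Psi|\les d,\qquad |\Phi|\les\jx^{-2}+d,\qquad \|\Phi\|_{H^4}+\|\Psi\|_{H^4}\les1 .
\eeq

Define $\Theta_0=\Psi$. Let $\Theta_k=\DD\Theta_{k-1}$ for odd $k$, and $\Theta_k=\bar\DD\Theta_{k-1}$ for even $k\geq2$.

\begin{lemma}\label{comm}
For $k\le4$ we have $\DD_0\Theta_k=i\Theta_{k+2}+G_k$ with $\|G_k\|_{L^1L^2}\les\e^2$. Moreover, for $\sigma=0$ and $\sigma=-\frac45$,
\beq\label{ell}
\|\psi\|_{H^4_\sigma}\les\|\Theta_4\|_{L^2_\sigma}+\|\psi\|_{L^2_\sigma}.
\eeq
\end{lemma}

\begin{proof}
On a unit disc $B$, with center $x_B$, we use Moser's inequality
$$\Big\|\prod_l\nabla^{k_l}f_l\Big\|_{L^2(B)}\les\sum_l\|f_l\|_{H^k(B)}\prod_{l'\neq l}\|f_{l'}\|_{L^\infty(B)},\qquad \sum_lk_l\le k .$$
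The functions $a_1$, $a_2$ and $(1+|v|^2)^{\pm1}$ are bounded in $H^4(B)$, uniformly in $B$.

We have $G_0=0$. For odd $k$ we have $G_k=\DD G_{k-1}+[\DD_0,\DD]\Theta_{k-1}$, and for even $k$ the same formula holds with $\bar\DD$. By \eqref{str} the commutators are bilinear in $\DD\Psi$ and $(\Phi,\Psi)$. So, up to conjugation, $G_k$ is a sum of products of two factors $\Psi$, one factor $\Phi$ or $\Psi$, and possibly some factors $a_1,a_2$. In each product there are at most four derivatives in all. By \eqref{size},
$$\|G_k\|_{L^2(B)}\les d\,\langle x_B\rangle^{-2}\|\Psi\|_{H^4(B)}+d^2\big(\|\Phi\|_{H^4(B)}+\|\Psi\|_{H^4(B)}\big).$$
Square summing over a covering, we find $\|G_k\|_{L^2}\les d\,\|\psi\|_{H^4_{-2}}+d^2$. This has norm $\les\e^2$ in $L^1_t$.

In the same way $\|\Theta_4-\Delta^2\Psi\|_{L^2(B)}\les\|\Psi\|_{H^3(B)}$. Elliptic regularity gives $\|\psi\|_{H^4_\sigma}\les\|\Theta_4\|_{L^2_\sigma}+\|\psi\|_{H^3_\sigma}$, and \eqref{ell} follows by interpolation.
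\end{proof}

\begin{proof}[Proof of \eqref{aE}]
By \eqref{veq}, and since $\Db v=\psi-\bar\kappa v^2$,
$$\frac12\frac d{dt}\|v\|_{L^2}^2=-\im\int(\kappa\bar v-\Gamma)\psi\,\bar v\,dx .$$
For $t_0\le T$, the function $g=1_{[0,t_0]}v$ satisfies $\|g\|_{L^\infty L^2}+[g]_{L^2_{-4/5}}\les\e$. So \eqref{b2} and Proposition \ref{algebra} c) give $\|v(t_0)\|_{L^2}^2\les\delta^2+\e^3$.

Next, $\langle\Theta_{k+2},\Theta_k\rangle=-\|\Theta_{k+1}\|_{L^2}^2$ is real. Hence Lemma \ref{comm} gives $\|\Theta_k(t)\|_{L^2}\les\delta+\e^2$ for $k\le4$. By \eqref{ell}, $\|\psi\|_{H^4}\les\delta+\e^2$. It remains to observe that
$$\|v\|_{H^5}\les\|v\|_{L^2}+\|\Db v\|_{H^4}\les\|v\|_{L^2}+\|\psi\|_{H^4}+\e^2 .$$
\end{proof}

\begin{proof}[Proof of \eqref{aS}]
The function $\Theta=\Theta_3$ solves
$$\DD_0\Theta=i\DD_j\DD_j\Theta+G,\qquad |G|\le|G_3|+|F_{12}||\Theta| ,$$
where Latin indices are summed over $1,2$. The weight $\omega=\jx-\frac12\jx^{2/5}$ satisfies
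$$|\nabla\omega|+|\Delta\omega|\les1,\qquad \nabla^2\omega\gtrsim\jx^{-8/5},\qquad |\Delta^2\omega|\les\jx^{-2}.$$
Let $M(t)=\int\partial_j\omega\,\im(\bar\Theta\DD_j\Theta)dx$, so that $|M|\les\cE^2$. The Morawetz identity reads
$$M'=2\int\partial_j\partial_k\omega\,\re(\overline{\DD_j\Theta}\,\DD_k\Theta)dx-\frac12\int\Delta^2\omega\,|\Theta|^2dx+\mathrm{Err},$$
$$|\mathrm{Err}|\les\sum_j\int\Big(|F_{12}||\Theta||\DD_j\Theta|+|F_{0j}||\Theta|^2+|G|\big(|\Theta|+|\DD_j\Theta|\big)\Big)dx .$$
By \eqref{str} and \eqref{size}, $|F_{12}|\les\jx^{-4}+d^2$ and $|F_{0j}|\les\jx^{-2}+d\,|\Theta_1|$. Moreover $\|\Theta_1\|_{L^8}\les d$ and $\|\Theta\|_{H^1}\les\e$. Therefore
$$|\mathrm{Err}|+\int|\Delta^2\omega||\Theta|^2dx\les\|\psi\|_{H^3_{-1}}\|\psi\|_{H^4_{-1}}+\e^2d^2+\e\|G_3\|_{L^2}.$$
We integrate over $[0,T]$ and use \eqref{ell}. This gives
$$\cS^2\les\cE^2+\cS\,\|\psi\|_{L^2H^3_{-4/5}}+\e^3 .$$
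By interpolation we obtain $\cS\les\cE+\|\psi\|_{L^2L^2_{-4/5}}+\e^{3/2}$. Finally $L^8\subset L^2_{-4/5}$, because $\jx^{-4/5}\in L^{8/3}$.
\end{proof}

\section{Proof of the main result}\label{end}

We first complete the proof of Proposition \ref{apriori}. Since $v$ and $\Gamma$ are bounded in $W^{2,\infty}$, the equations \eqref{veq} and \eqref{peq} give
\beq\label{time}
\|v_t\|_{L^2H^1_{-4/5}}+\|\psi_t\|_{L^2H^1_{-4/5}}\les\cS .
\eeq

\begin{proof}[Proof of \eqref{aM}]
By \eqref{Dbar} and \eqref{b2}, the right side of \eqref{peq} has norm $\les\e^2$ in $L^1\cH+X(Y^*)$. By \eqref{psi} and Lemma \ref{hardy}, $\|\psi(t)\|_\cH\les\cE$. So Theorem \ref{linear} bounds $\Pi_\Lambda\psi$ in $W(Y)\cap L^2Y$ by $C_\Lambda(\cE+\e^2)$.

The function $(1-\Pi_\Lambda)\psi$ has the same norm in $X(Y)$ and in $L^2Y$. The distributional derivative of $\psi$ is $\psi_t$ plus two point masses. Hence Plancherel and \eqref{time} give
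$$\|(1-\Pi_\Lambda)\psi\|_{L^2Y}\les\Lambda^{-1}\|\psi_t\|_{L^2Y}+\Lambda^{-1/2}\|\psi\|_{L^\infty Y}\les\Lambda^{-1/2}\e .$$
Lastly, \eqref{veq} and \eqref{b2} show that $\|v_t\|_{W(L^2_{-4/5})}\les\|\psi\|_{W(Y)}+\e^2$.
\end{proof}

\begin{proof}[Proof of \eqref{aD0} and \eqref{aD1}]
By \eqref{flat}, on $[0,T]$ we have
$$\n\psi=e^{it\Delta}(\n\psi(0))-i\db\,\cI(\n\Gamma_2\psi)-i\db\,\cI(\n\Gamma_1\psi)+\cI F_* .$$
For the first two terms we use the dispersive estimate $\|e^{it\Delta}\|_{L^{8/7}\to L^8}\les|t|^{-3/4}$. Since $\|\psi(0)\|_{W^{1,1}\cap H^4}\les\delta$, the first term is $\les\delta\langle t\rangle^{-3/4}$ in $W^{1,8}$, which is square integrable. Convolution with $|t|^{-3/4}$ maps $L^{4/3}$ into $L^2$. So by \eqref{b3} the second term is $\les\e^2$ in $L^2W^{1,8}$. The third obeys the same bound, by \eqref{b3} and by \eqref{f2} applied to $\n\Gamma_1\psi$ and to its gradient.

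In view of Proposition \ref{free}, it remains to check that
\beq\label{Fs}
\|F_*\|_{L^2H^1_{6/5}}\les\cS,\qquad \|F_*\|_\sharp\les\cM+\e^2 .
\eeq
The first bound follows from \eqref{time}. For the second, Young's inequality gives
$$\|F\|_\sharp\les\|F\|_{W(L^2_{6/5})}+\|F\|_{L^2L^2_{6/5}}.$$
Thus $\cO\nabla\psi+\cO\psi$ contributes $\les\cM$, and by \eqref{b2} the term $\cO\Gamma\psi$ contributes $\les\e^2$.

The term $2\n\bar\kappa vv_t$ is $\les\e^2$ in $L^2L^2_{6/5}$, which settles $j=0$. It differs from the distributional time derivative of $\n\bar\kappa v^2$ by two point masses of size $\les\e^2$ in $L^2_{6/5}$. By \eqref{b1}, $[\n\bar\kappa v^2]_{L^2_{6/5}}\les\e^2$. So \eqref{tail} gives, for $j\geq1$,
$$\|S_j(2\n\bar\kappa vv_t)\|_{L^2L^2_{6/5}}\les2^{-j}2^{j/2}\e^2+2^{-j/2}\e^2 .$$
This proves \eqref{Fs}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T}]
{\bf Global existence.} We use \eqref{aE}, \eqref{aM}, \eqref{aD0}, \eqref{aS} and \eqref{aD1}, in this order. As long as $\e\le\e_0$ they give
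$$\e\le C\Lambda^{-1/2}\e+C_\Lambda(\delta+\e^{3/2}),$$
with $C$ independent of $\Lambda$. Fixing $\Lambda$ large we get $\e\les\delta+\e^{3/2}$.

The quantity $\e$ is finite and continuous in $T$. For the $W$ norms this holds because they are bounded by $L^1$ norms. At $T=0$ we have $\e\les\delta$. If $\delta_0$ is small, a continuity argument shows that $\e\les\delta$ for every $T$ in the interval of existence. In particular $\|u(t)-Q\|_{H^5}\les\delta$, and the solution is global. This proves a).

{\bf The limiting harmonic map.} Let $E=L^2_{-4/5}$. We have $1_{[0,T]}v_t=F^0_T+F^1_T$, with $F^0_T$ bounded in $L^1E$ and $F^1_T$ bounded in $X(E)$. Along a sequence $T\to\infty$, $F^1_T$ converges weakly in $L^2E$. Then $F^0_T$ converges weakly in $L^2$ on bounded intervals. By lower semicontinuity of the norms,
$$1_{t>0}v_t=F^0+F^1,\qquad F^0\in L^1E,\quad F^1\in X(E).$$
Each $S_jF^1$ has a primitive in $H^1(\R;E)$. It vanishes at infinity and, by Cauchy--Schwarz in $\tau$, it is bounded by $C2^{j/2}\|S_jF^1\|_{L^2E}$. The series of these primitives converges uniformly. Hence $v(t)$ has a limit $v_+$ in $E$ as $t\to+\infty$.

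By a), $\|v_+\|_{H^5}\les\delta$ and the convergence holds locally in $C^1$. By \eqref{peq}, $\psi_t$ is bounded in $H^2\subset W^{1,8}$. So $d$ is Lipschitz and square integrable, and $d(t)\to0$. It follows that $\Db v_++\bar\kappa v_+^2=0$. Thus $v_+$ is the coordinate of a holomorphic map $Q_+$ with $\|Q_+-Q\|_{H^5}\les\delta$. This map is harmonic and has the same degree as $Q$.

The local convergence and \eqref{b1} show that $\|\nabla_A(v-v_+)\|_{L^\infty}\to0$. Since $\|g\|_{L^\infty}^2\les\|g\|_{L^2}\|\nabla|g|\|_{L^\infty}$ and $|\nabla|g||\le|\nabla_Ag|$, we also have $\|v-v_+\|_{L^\infty}\to0$. Therefore $u(t)\to Q_+$ in $W^{1,\infty}$.

{\bf The radiation.} In two dimensions, polar coordinates and Plancherel in time give $\|e^{it\Delta}g\|_{L^\infty_xL^2_t}\les\|g\|_{L^2}$. By duality,
$$\Big\|\int e^{-it\Delta}F(t)dt\Big\|_{L^2}\les\|F\|_{L^2L^2_{6/5}+L^1L^2}.$$
By \eqref{b3} and \eqref{Fs}, the right side of \eqref{flat} belongs to this space on $(0,\infty)$. Hence $e^{-it\Delta}(\n\psi)$ converges in $L^2$.

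We subtract from \eqref{dbar} the same identity for $v_+$, and find $\db(\n(v-v_+))=\n\psi+o(1)$ in $L^2$. Let $w$ and $w_\infty$ be the first components of $\n v$ and $\n v_+$. Then $e^{-it\Delta}(w-w_\infty)$ is $O(\delta)$ in $H^5$, and its gradient converges in $L^2$. So there is $w_+$ with $\|w_+\|_{H^5}\les\delta$ and
\beq\label{scat}
\|\nabla\big(2(w-w_\infty)-e^{it\Delta}w_+\big)\|_{L^2}\to0 .
\eeq

On any fixed disc, both $\nabla(u-Q_+)$ and $\nabla(w-w_\infty)$ tend to zero. Outside a large disc $w=v\bar p/p$, and with $z_Q=q/p$ we have
$$u=\Sigma\Big(\frac{z_Q+w}{1-\bar z_Qw}\Big),\qquad Q_+=\Sigma\Big(\frac{z_Q+w_\infty}{1-\bar z_Qw_\infty}\Big).$$
The differential of $\Sigma$ at $0$ is $\zeta\mapsto(2\zeta,0)$. So the chain rule gives there
\begin{multline*}
\big|\nabla(u-Q_+)-(2\nabla(w-w_\infty),0)\big|\les|w-w_\infty|\big(|\nabla z_Q|+|\nabla w_\infty|\big)\\
+\big(|z_Q|+|w_\infty|+|w-w_\infty|\big)|\nabla(w-w_\infty)| .
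\end{multline*}
The right side tends to zero in $L^2$. Indeed, $w-w_\infty$ is bounded in $H^1$ and tends to zero in $W^{1,\infty}$, while $z_Q$ and $w_\infty$ have gradients in $L^2$ and vanish at infinity. Together with \eqref{scat}, this proves b).
\end{proof}

\end{document}
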